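\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Of}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\Dt}{\widetilde{\mathcal{D}}}
\newcommand{\Ut}{\widetilde{U}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\ps}{[\![t]\!]}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Loc}{Loc}
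\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{A Beilinson--Bernstein theorem for the quantum group of a formal group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be a split semisimple Lie algebra and $F$ a one-dimensional formal group law, over a torsion-free ring in which the order of the Weyl group is invertible. We show that $U(\g)$ has exactly one flat deformation $U_F$ which can be realised by $F$-difference operators on the flag variety. The multiplicative law gives the Drinfeld--Jimbo quantum group, and laws of different heights give different deformations. We then specialise $U_F$ at a point of $F$ over a complete discrete valuation ring, and prove the Beilinson--Bernstein theorem for the resulting Banach algebra: in derived form for regular weights, and in abelian form for regular dominant weights. In particular, Lubin--Tate groups and formal groups of elliptic curves have analytic quantum groups with a localisation theory, in every Lie type.
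\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
Let $\oo$ be a complete discrete valuation ring with uniformiser $\pi$, fraction field $L$ and residue field $k$ of characteristic $p>0$. When $L$ has characteristic zero, the localisation theorem of Beilinson and Bernstein \cite{BB} has two analytic versions. One concerns completed enveloping algebras, and is due to Noot-Huyghe \cite{NH} and Ardakov--Wadsley \cite{AW}. The other, which builds on Backelin--Kremnizer \cite{BK}, concerns completed quantum groups.

\begin{thm}[Dupr\'e \cite{Du}]
Suppose that $q\equiv1\pmod\pi$ is not a root of unity, that $p\nmid|W|$ and that $\lambda$ is regular and dominant. Then coherent $\lambda$-twisted $D$-modules on the analytic quantum flag variety are equivalent to finitely generated modules over the completed central reduction $\widehat{U_q^\lambda}$ of the quantum group.
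\end{thm}

The algebras in the two theorems have the same reduction modulo $\pi$. What distinguishes them is the group in which weights take their values, which is additive in one case and multiplicative in the other. Over a $p$-adic base there are many more formal groups. Does each of them have a quantum group, and does localisation hold for it?

The first question also arises in topology, where these two groups correspond to cohomology and $K$-theory. Yang and Zhao \cite{YZ1,YZ2} use quivers to attach \emph{affine} quantum groups to oriented cohomology theories, and point out that Lusztig's construction in finite type has no counterpart there. Devalapurkar \cite{De1} meets formal group analogues of differential operators on tori in his work on the geometric Satake equivalence with generalised coefficients. In this paper we answer both questions.

\subsection{The quantum group of a formal group}\label{def}
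Put $\Lambda=\Z[1/|W|]$, and let $F$ be a commutative one-dimensional formal group law over a torsion-free $\Lambda$-algebra $R$. Define
\[
F_t(x,y)=t^{-1}F(tx,ty)\in R[x,y]\ps,\qquad \ang a=t^{-1}\exp_F(a\log_Ft)\in R_\Q[a]\ps .
\]
Then $\ang a\equiv a\pmod t$ and $\ang{a+b}=F_t(\ang a,\ang b)$. For $n\in\Z$ we have $\ang n=[n]_F(t)/t\in R\ps$. The law $x+y+xy$ gives $\ang a=(q^a-1)/(q-1)$ with $q=1+t$.

Let $D$ be a torsion-free $R$-algebra. A \emph{lattice} in $D_\Q\ps$ is a $t$-adically closed $R\ps$-submodule $A$ with $A\cap tD_\Q\ps=tA$ and with image $D$ modulo $t$. A \emph{form} of $D$ is a lattice which is a subring. \emph{Conjugation} of forms always means conjugation by $1+tD_\Q\ps$. By Whitehead's lemma, every $t$-adically complete and $t$-torsion-free deformation of $U=U(\g_R)$ is isomorphic to a form of $U$. So our problem is one of integrality.

Let $X$ be the flag variety and $Y\to X$ the basic affine space. A \emph{chart} is an affine open $V\subset X$, with an open embedding $(x_i)$ into affine space and a trivialisation of $Y$ over $V$. It is \emph{dense} if it meets every fibre of $X\to\operatorname{Spec}\Lambda$. On a chart, $U$ embeds in the ring $\Dt(V)$ of differential operators on $V$ with coefficients in $S=R[h_1,\dots,h_r]$, where the $h_j$ are the simple coroots. Put
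\[
S_F=R[\ang{h_1},\dots,\ang{h_r}]\ps .
\]
Let $A_0^\square(V)\subset\Dt(V)_\Q\ps$ be the closed subalgebra generated by $S_F$, by the functions on $V$ and by the \emph{$F$-derivatives} $x_i^{-1}\ang{x_i\partial_i}$.

\begin{definition}
An \emph{$F$-quantum group} is a form of $U$ which is contained in a conjugate of $A_0^\square(V)$ for some dense chart $V$.
\end{definition}

\subsection{General strategy}
We use neither generators and relations nor a coproduct. The argument has four steps.
\begin{enumerate}
\item We show that, up to conjugation, the ring of $F$-difference operators does not depend on coordinates, and that approximate conjugations can be completed to exact ones.
\item It follows that the obstructions to gluing these rings lie in the cohomology of a sheaf built from Frobenius twists of $\Of_{T^*X}$ in positive characteristics. This cohomology vanishes.
\item Partial Fourier transforms make $W$ act on the global sections, and $U_F$ is the ring of invariants. Uniqueness follows from a purity lemma.
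\item In the localisation theorem, the same Fourier transforms replace the usual tensor products with finite-dimensional representations.
\end{enumerate}

\subsection{Main results}\label{results}

\begin{thmx}\label{thmA}
There is an $F$-quantum group $U_F$, and it is unique up to conjugation. Its centre is $S_F^W$. The deformations $U_F$ and $U_{F'}$ of $U$ are isomorphic if and only if there is an isomorphism $\varphi\in x+tR[x]\ps$ from $F_t$ to $F'_t$ with $\varphi(1)=1$.
\end{thmx}

In particular, the deformation $U_F$ determines the ideal generated by $[p]_F(t)$, and hence the height of $F$. For the additive law $U_F=U\ps$. The next result justifies our terminology.

\begin{thmx}\label{thmB}
Let $F=x+y+xy$ over $\Lambda$, and let $q=1+t$. Then $U_F$ is isomorphic to the closed $\Lambda\ps$-subalgebra of the Drinfeld--Jimbo algebra generated by the Chevalley generators $E_i^\pm$ and the elements $(q^{H_i}-1)/(q-1)$.
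\end{thmx}

Now let $L$ have any characteristic, and assume that $p\nmid|W|$. Let $F$ be a formal group law over $\oo$ and let $\tau\in\pi\oo$. Apply Theorem \ref{thmA} to the universal law, specialise to $(F,\tau)$ and complete. This gives a flat $\oo$-algebra $U_\oo$ with reduction $U(\g_k)$.

Let $\mathbb G$ be the set $\oo$ with the group law $F_\tau$, written additively. A \emph{weight} is a homomorphism $\lambda$ from the coroot lattice to $\mathbb G$. The element $1\in\mathbb G$ maps $\Z$ to $\mathbb G$, and maps the weight lattice $P$ to the group of weights. We call $\lambda$ \emph{regular} if $(\lambda+\rho)(\alpha^\vee)\ne0$ for all roots $\alpha$. We call it \emph{dominant} if
\[
(\lambda+\rho)(\alpha^\vee)+n\cdot1\neq0\quad\text{in }\mathbb G\qquad\text{for all }\alpha>0\text{ and }n\ge1 .
\]
Each weight gives a central reduction $U^\lambda$ of $U_\oo$, and a sheaf $\D^\lambda$ of twisted $F$-difference operators on the \emph{ordinary} flag variety; see section \ref{spec}.

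\begin{thmx}\label{thmC}
For every $F$, $\tau$ and $\lambda$ we have $R\Gamma(\D^\lambda)=U^\lambda$. Moreover:
\begin{enumerate}
\item if $\lambda$ is regular, then $R\Gamma\colon D^b_{\mathrm{coh}}(\D^\lambda_L)\to D^b_{\mathrm{fg}}(U^\lambda_L)$ is an equivalence;
\item if $\lambda$ is dominant, then coherent $\D^\lambda_L$-modules have no higher cohomology;
\item if $\lambda$ is regular and dominant, then $\Gamma$ is an equivalence from coherent $\D^\lambda_L$-modules to finitely generated $U^\lambda_L$-modules.
\end{enumerate}
\end{thmx}

The point $\tau$ may be a torsion point, which is the analogue of a root of unity. The weight $\lambda$ need not be regular modulo $\pi$.

\subsection{Relation to earlier work}
In the abstract of the lecture \cite{De2}, Devalapurkar announces a construction of an associative algebra $U_F(G)$ for each formal group law, coming from Langlands duality. The idea that such an algebra exists, and the notation, are his. We know of no written account of that construction and have not compared it with ours. For the additive and multiplicative laws, many localisation theorems of the shape of Theorem \ref{thmC} are known \cite{NH,AW,BMR,BK,Ta,Du}. We know of none for other laws.

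The $F$-derivative is due to Raksit, and is studied by Devalapurkar and Misterka \cite{DM}. For the multiplicative law, independence of coordinates is the subject of conjectures of Scholze \cite{Sch}; see also \cite{Ch}. We need, and prove, only a non-canonical version. The sheaves of section \ref{acyc} are closely related to the centres computed by Stewart and Vologodsky \cite{SV}. Realisations of quantum groups in quantum tori go back to Feigin \cite{Ber,SS}; for Theorem \ref{thmB} we need one that is integral at $q=1$. The proof of Theorem \ref{thmC}(1) follows the pattern of \cite{BMR,MN}, and that of (2) is modelled on Demazure's proof of Bott's theorem \cite{Dem}.

\subsection{Further questions}
We do not prove a Satake equivalence for $U_F$, although \cite{De1} suggests that there should be one. We also leave aside the primes dividing $|W|$.

\subsection{Structure of the paper}
Section 2 contains the local theory. Sections 3, 4 and 5 prove Theorems \ref{thmA}, \ref{thmB} and \ref{thmC} respectively. Section 5 does not depend on Section 4.

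\subsection{Conventions and notation}
Let $G\neq1$ be a split, simply connected semisimple group over $\Lambda$, with Lie algebra $\g$ and opposite Borel subgroups $TN$ and $B^-=TN^-$. We put $X=B^-\backslash G$ and $Y=N^-\backslash G$. The translates $V_w$, $w\in W$, of the big cell cover $X$. The direct image of $\Of_Y$ on $X$ is $\bigoplus_{\mu\in P}\Of(\mu)$. Here $\Of(\mu)$ is globally generated for $\mu\in P^+$, and a coroot $h$ acts on it by $\mu(h)$. We write $h_\alpha$ for $\alpha^\vee$ viewed in $S$. The group $W$ acts on $S$, on $S_F$ and on weights by the dot action.

Differential operators are crystalline, that is, without divided powers. Sheaves on $X$ are tacitly tensored with $R$. We write $M_\Q=M\otimes\Q$, and call an element of $M_\Q$ \emph{integral} if it lies in $M$. A \emph{prime} is always a prime not dividing $|W|$, and is therefore very good for $G$.

\section{Difference operators attached to a formal group}

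\subsection{Comparing forms}
An inclusion between lattices is an equality. Suppose that two forms $A,A'$ of $D$ have the same image modulo $t^n$, where $n\ge1$. Lift $a\in D$ to elements $\tilde a\in A$ and $\tilde a'\in A'$ which agree modulo $t^n$. The coefficient of $t^n$ in $\tilde a'-\tilde a$ is well defined modulo $D$, and gives an $R$-linear derivation
\[
\delta_n(A,A')\colon D\to D_\Q/D .
\]
It vanishes if and only if $A\equiv A'\pmod{t^{n+1}}$. We have $\delta_n(A,A'')=\delta_n(A,A')+\delta_n(A',A'')$. If $g\equiv1+t^nf\pmod{t^{n+1}}$, then $\delta_n(A,gAg^{-1})=[f,-]$.

\subsection{Symbols}\label{symb}
In this section $C=R[z][1/u]$, where $z=(z_i)$ is a finite set of variables and $0\ne u\in\Lambda[z]$. After localising $R$, we may assume that $u$ is \emph{primitive}, meaning non-zero modulo every prime. Then $C\cap R_\Q[z]=R[z]$.

Let $D(C)$ be the ring of differential operators, and let $\sigma\colon D(C)_\Q\to C[\xi]_\Q$ be the total symbol, $\sigma(c\partial^\beta)=c\xi^\beta$. Then
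\begin{equation}\label{eqsymb}
\sigma[\partial_i,f]=\partial\sigma(f)/\partial z_i,\qquad \sigma[f,z_i]=\partial\sigma(f)/\partial\xi_i .
\end{equation}
Hence $[f,D(C)]\subset D(C)$ if and only if the differential $d\sigma(f)$ is integral.

\begin{lem}
Let $R=\Lambda$, and let $m$ be a power of a prime $p$.
\begin{enumerate}
\item The image in $C/p$ of $H^0_{\mathrm{dR}}(C/m)$ is the ring of $m$-th powers.
\item If $C'=C[1/u']$ with $u'$ primitive, then $H^1_{\mathrm{dR}}(C/m)\to H^1_{\mathrm{dR}}(C'/m)$ is injective.
\end{enumerate}
\end{lem}

\begin{proof}
Since $u(z^m)\equiv u^m\pmod p$, the ring $C/m$ is free over $C_m=(\Z/m)[z^m][1/u(z^m)]$, with basis the $z^\alpha$ for $0\le\alpha_i<m$. So its de Rham complex is $C_m\otimes K^\bullet$, where $K^\bullet$ is the subcomplex spanned over $\Z/m$ by the corresponding forms $z^\alpha dz_I$. Its cohomology is $C_m\otimes H^\bullet(K)$. Every element of $H^0(K)$ is constant modulo $p$, which gives (1). The map $C_m\to C'_m$ is an injection of free $\Z/m$-modules, so it splits. This gives (2).
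\end{proof}

We will also work with gradings of $C$ for which $u$ and all coordinates are homogeneous. In that case every construction below takes data of degree zero to data of degree zero.

\subsection{The standard form}
Put $\theta_i=z_i\partial_i$ and $\nabla_i=z_i^{-1}\ang{\theta_i}$. Since $a$ divides $\ang a$, the $\nabla_i$ are commuting elements of $D(R[z])_\Q\ps$, and $\nabla_i\equiv\partial_i\pmod t$. Write $F=x+y+\sum_{j,l\ge1}a_{jl}x^jy^l$. The addition formula for $\ang{\ }$ gives the Leibniz rule
\begin{equation}\label{leib}
\nabla_i(bc)=\nabla_i(b)\,c+b\,\nabla_i(c)+\sum_{j,l\ge1}a_{jl}t^{j+l-1}\,\nabla_i(z_i\nabla_i)^{j-1}(b)\cdot(z_i\nabla_i)^l(c).
\end{equation}

\begin{lem}
The $\nabla_i$ preserve $C\ps$. The closed $R\ps$-subalgebra $A^\square$ generated by $C$ and the $\nabla_i$ consists of the convergent sums $\sum c_\beta\nabla^\beta$ with $c_\beta\in C\ps$. In particular it is a form of $D(C)$.
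\end{lem}

\begin{proof}
We have $\nabla_i(z^\alpha)=\ang{\alpha_i}z^\alpha/z_i$, so $R[z]\ps$ is preserved. Any $c\in C$ is $u^{-M}c'$, with $c'$ a polynomial and $M$ as divisible as we like. All derivatives of $u^{-M}$ lie in $MC$, while modulo a given power of $t$ the operator $\nabla_i$ has bounded denominators. This proves the first claim. By \eqref{leib} we then have $[\nabla_i,c]\in C+tA^\square$, and the rest follows by successive approximation.
\end{proof}

We call $A^\square$ the \emph{standard form} for the coordinates $z$.

\subsection{Exponentials}\label{exp}
For $f\in C_\Q\ps$, let differential operators act on the rank one module $e^fC_\Q\ps$ by $\partial_ie^f=(\partial_if)e^f$. Call $f$ \emph{admissible} if the $\nabla_i$ preserve $e^fC\ps$, and \emph{admissible modulo $t^j$} if they preserve its image modulo $t^j$. By \eqref{leib}, both properties are stable under sums. By \eqref{leib} and induction on $j$, it is enough to check them on the generator $e^f$.

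\begin{prop}
Suppose that $f_0\in C_\Q$ has integral differential, and let $n\ge0$. Then there is an admissible $f\equiv t^nf_0\pmod{t^{n+1}}$.
\end{prop}

\begin{proof}
\emph{Step 1: monomials.} Let $m\ge1$, let $y$ be a variable and put $\vartheta=y\,d/dy$. Since $\vartheta$ is bijective on $yR_\Q[y]$, the equation
\[
\ang{m\vartheta}\,e^{\ell_m}=y\,e^{\ell_m}
\]
can be solved order by order in $t$ for $\ell_m\in yR_\Q[y]\ps$, and $\ell_m\equiv y/m\pmod t$. We have $\ang{m\vartheta}\,y^a=y^aF_t(\ang{ma},\ang{m\vartheta})$. By induction on the order in $t$, it follows that $\ang{m\vartheta}$ maps $e^{\ell_m}R[y]\ps$ into $y\,e^{\ell_m}R[y]\ps$. The same then holds for $\ang{am\vartheta}$, for every integer $a$.

Now let $c\in R$, and suppose that $m$ divides every $\alpha_i$. On functions of $y=t^ncz^\alpha$, the operator $\theta_i$ acts as $\alpha_i\vartheta$. Also $z_i$ divides $y$ unless $\alpha_i=0$. Hence $\ell_m(t^ncz^\alpha)$ is admissible. It is congruent to $t^ncz^\alpha/m$ modulo $t^{n+1}$.

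\emph{Step 2: for each $j$, we can find $f$ admissible modulo $t^j$.} Choose $m$ with $mf_0\in C$, and let $M$ be a large multiple of $m$. Then $u^Mf_0$ lies in $\frac1mR[z]$ and has integral differential. So
\[
u^Mf_0=\sum_\alpha c_\alpha z^\alpha/m_\alpha,\qquad c_\alpha\in R,\quad m_\alpha=\gcd(m,\alpha_1,\alpha_2,\dots).
\]
Put $v=u^{-M}$ and $f=\sum_\alpha\ell_{m_\alpha}(t^nc_\alpha vz^\alpha)$. Modulo $t^j$, the denominators of $f$ are bounded independently of $M$, and $e^{-f}\nabla_ie^f$ is a fixed polynomial in $z$ and the derivatives of $f$. If $v$ were a constant, this expression would be integral, by Step 1 over $R[v]$. The remaining terms involve derivatives of $v$, which lie in $MC$. So they too are integral once $M$ is sufficiently divisible.

\emph{Step 3: passage to the limit.} Let $f$ be admissible modulo $t^j$. If its leading term is $t^af_a$ with $a<j$, then $df_a$ is integral. By Step 2 we can cancel such leading terms one after another, and find $f'$ which is admissible modulo $t^{j+1}$ with $f+f'\equiv0\pmod{t^j}$. Doing the same for $f'$, we obtain an element congruent to $f$ modulo $t^j$ and admissible modulo $t^{j+1}$. Start from $j=n+1$ and iterate.
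\end{proof}

\subsection{Change of coordinates}\label{coord}
We use these exponentials as generating functions for canonical transformations.

\begin{prop}
\begin{enumerate}
\item The standard forms for two coordinate systems $z,z'$ on $C$ are conjugate.
\item If $f\in D(C)_\Q$ satisfies $[f,D(C)]\subset D(C)$ and $n\ge1$, then some $g\equiv1+t^nf\pmod{t^{n+1}}$ normalises $A^\square$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $A$ and $A'$ be the standard forms for $z$ and $z'$. Put $\phi_0=\sum_i\ell_1(z'_i\xi_i)$, where $\deg\xi_i=-\deg z_i'$ in the graded case. Then
\[
\nabla'_i\,e^{\phi_0}=\xi_i\,e^{\phi_0},\qquad\nabla_{\xi_i}e^{\phi_0}=z'_i\,e^{\phi_0}.
\]
The map $\kappa\colon a\mapsto a(e^{\phi_0})$ is a bijection from $D(C)_\Q\ps$ to $e^{\phi_0}C[\xi]_\Q\ps$, because modulo $t$ it is the total symbol for $z'$. It is a map of left modules, and
\[
\kappa(a\nabla'_i)=\xi_i\,\kappa(a),\qquad\kappa(az'_i)=\nabla_{\xi_i}\kappa(a).
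\]

Suppose that $\phi\equiv\phi_0\pmod t$ is admissible on $C[\xi]$ for the coordinates $(z,\xi)$. Identify $e^\phi$ with $e^{\phi_0}\exp(\phi-\phi_0)$, and put $g=\kappa^{-1}(e^\phi)$, so that $g\equiv1\pmod t$. The lattice $\kappa^{-1}(e^\phi C[\xi]\ps)$ is a left $A$-module containing $g$, so it equals $Ag$. It is also stable under right multiplication by the $z'_i$ and $\nabla'_i$. Hence $gz'_ig^{-1}$ and $g\nabla'_ig^{-1}$ lie in $A$. An element of $A$ which is invertible modulo $t$ is invertible, so $gA'g^{-1}\subset A$. Therefore $gA'g^{-1}=A$.

For (1), such a $\phi$ exists by Proposition \ref{exp}, applied to $\sum z'_i\xi_i$ with $n=0$. For (2), take $z'=z$, so that $\phi_0$ is admissible by Step 1 above. Put $\phi=\phi_0+\phi_1$, with $\phi_1$ admissible and congruent to $t^n\sigma(f)$ modulo $t^{n+1}$.
\end{proof}

\begin{cor}
Suppose that $A$ and $A'$ are conjugates of standard forms, and that $A\equiv A'\pmod{t^n}$. Then $A'=gAg^{-1}$ for some $g\equiv1\pmod{t^n}$. In particular $\delta_n(A,A')=[f,-]$ for some $f\in D(C)_\Q$.
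\end{cor}

\begin{proof}
By (1) we have $A'=gAg^{-1}$ for some $g$. If $g\equiv1+t^mf\pmod{t^{m+1}}$ with $m<n$, then $[f,-]=\delta_m(A,A')=0$. By (2), we can increase $m$ by multiplying $g$ by an element normalising $A$.
\end{proof}

Note that an element which conjugates one standard form to another continues to do so after further localisation of $C$.

\section{The flag variety and the algebra $U_F$}

\subsection{Classical differential operators}\label{class}
Let $\bD=\bigoplus_{\mu\in P}\bD_\mu$ be the direct image on $X$ of the sheaf of differential operators on $Y$. Put $\Dt=\bD_0$, so that $\bD_\mu=\Of(\mu)\otimes\Dt$. Over a field of characteristic $p\nmid|W|$, we use the following facts. In them $\bar\D$ is the specialisation of $\Dt$ at a character of $S$.
\begin{enumerate}
\item[(a)] $H^i(X,\Sym^a\mathcal T_X\otimes\Of(\mu))=0$ for $i>0$, $a\ge0$ and $\mu\in P^+$ \cite[Theorem 2]{KLT}.
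\item[(b)] $U^G=S^W$ and $\Gamma(\Dt)=U\otimes_{S^W}S$, and $\Gamma(\bar\D)$ is the corresponding central reduction of $U$ \cite[Proposition 3.4.1]{BMR}.
\item[(c)] $\Dt$ is a coherent sheaf of algebras on the Frobenius twist of $\tilde\g=T^*Y/T\subset X\times\g^*$. The function on $\tilde\g^{(1)}$ given by a coroot $h$ acts as $h^p-h$. The sheaf $\bar\D$ is an Azumaya algebra on a fibre of $\tilde\g^{(1)}\to\mathfrak t^{*(1)}$, which is a smooth symplectic variety \cite[\S2.3]{BMR}.
\end{enumerate}
By semicontinuity, (a) holds over $\Lambda$. A map of torsion-free $\Lambda$-modules is bijective if it is bijective over $\Q$ and injective modulo every prime. So over $\Lambda$, and hence over $R$, we have
\[
\Ut:=\Gamma(X,\Dt)=U\otimes_{S^W}S,\qquad U=\Ut^W .
\]

For a simple root $\alpha$, let $\eta\colon X\to X_\alpha$ be the associated $\mathbb P^1$-fibration. By a \emph{cell} of $X_\alpha$ we mean a Weyl translate of its big cell.

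\subsection{Two acyclic sheaves}\label{acyc}
Define subsheaves of $\Dt_\Q$ by
\[
\cP=\{f:[f,\bD]\subset\bD\},\qquad\cP'=\{f:[f,\Dt]\subset\Dt\}.
\]

\begin{lem}
The sheaves $\Dt$, $\Dt_\Q$, $\cP$ and $\cP'$ have no higher cohomology on $X$, on affine open subsets of $X$, or on $\eta^{-1}(V)$ for a cell $V$ of $X_\alpha$.
\end{lem}

\begin{proof}
By flatness we may take $R=\Lambda$. The sheaves $\Sym^a\mathcal T_X$ and their reductions modulo primes are acyclic on all these open sets. In the last case this holds because $\eta^{-1}(V)=V\times\mathbb P^1$. The claim for $\Dt$ and $\Dt_\Q$ follows.

Filter $\cP$ by the order of operators on $Y$. By \eqref{eqsymb}, the associated graded sheaf consists of the $T$-invariant functions on $T^*Y_\Q$ with integral differential. It contains the acyclic sheaf $\Of_{\tilde\g}$. The quotient is torsion, and we filter its $p$-primary part by the powers $p^j$ in the denominator. By Lemma \ref{symb}(1), the $j$-th layer is the sheaf of $p^j$-th powers in $\Of_{\tilde\g}/p$. As a sheaf of abelian groups this is isomorphic to $\Of_{\tilde\g}/p$, which is filtered by sums of the sheaves $\Sym^a\mathcal T_X/p$. Cohomology commutes with direct limits, so $\cP$ is acyclic.

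For $\cP'$, use the filtration by order in which $S$ has degree zero. The same argument applies, with $\Of_{T^*X}$ in place of $\Of_{\tilde\g}$ and with all layers tensored with $S$.
\end{proof}

\subsection{Gluing}\label{glue}
Homogeneous coordinates on the preimage in $Y$ of an open subset of $X$ give a sheaf of standard forms of $\bD$ on that subset. It contains $S_F$, because each coroot is an integral combination of the $\theta_i$. For a chart $V$, its part of degree zero is $A_0^\square(V)$. The latter is also the standard form for $V$ itself over the polynomial ring $R[\ang{h_1},\dots,\ang{h_r}]$, so Section 2 applies to it as well.

\begin{definition}
A \emph{sheaf of $F$-difference operators} is a subsheaf $\A\subset\bD_\Q\ps$ which is locally conjugate to a standard form under $1+t\Dt_\Q\ps$. We put $\A_\mu=\A\cap\bD_{\mu,\Q}\ps$.
\end{definition}

\begin{thm}
There is a sheaf of $F$-difference operators on $X$. On any open subset $X'$ with $H^1(X',\cP)=0$, two such sheaves are conjugate under $1+t\Dt(X')_\Q\ps$.
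\end{thm}

\begin{proof}
Suppose we have conjugates $A_w$ of standard forms on the $V_w$ which agree modulo $t^n$ on overlaps. For $n=1$ any choice will do. By the graded case of Corollary \ref{coord}, we have $\delta_n(A_w,A_{w'})=[f_{ww'},-]$, and the $f_{ww'}$ form a \v Cech cocycle with values in $\Dt_\Q/\cP$. By Lemma \ref{acyc}, there are $f_w\in\Dt(V_w)_\Q$ with $f_{ww'}\equiv f_w-f_{w'}$ modulo $\cP$. After conjugating each $A_w$ by $1+t^nf_w$, the forms agree modulo $t^{n+1}$. The conjugating elements converge, and the limiting forms glue.

Now suppose that $\A\equiv\A'\pmod{t^n}$ on $X'$. In the same way, $\delta_n(\A,\A')$ is a section of $\Dt_\Q/\cP$. It lifts to $f\in\Dt(X')_\Q$. Conjugate $\A$ by $1+t^nf$, and continue.
\end{proof}

We fix such a sheaf $\A$ on $X$.

\subsection{Fourier transforms}\label{four}
We recall the construction of Gelfand and Graev, as in \cite[\S3]{BBP}; it makes sense over $\Lambda$. For a simple root $\alpha$, the space $Y$ is the complement of the zero section in a symplectic vector bundle of rank two, whose base is a torus bundle over $X_\alpha$. The fibrewise Fourier transform is an automorphism $\Phi_\alpha$ of $\eta_*\bD$. It fixes $U$, acts on $S$ by $s_\alpha$, and takes degree $\mu$ to degree $s_\alpha\mu$.

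Over a cell $V$, the space $Y$ is $V\times(\mathbb A^2\smallsetminus0)\times\mathbb G_m^{r-1}$, with homogeneous coordinates. If $z_1,z_2$ are the coordinates on $\mathbb A^2$, then $h_\alpha=\theta_1+\theta_2$ and
\[
\Phi_\alpha\colon(z_1,z_2,\partial_1,\partial_2)\mapsto(\partial_2,-\partial_1,-z_2,z_1).
\]
The other coordinates and their derivatives are fixed.

\begin{prop}
There is $g_\alpha\in1+t\Ut_\Q\ps$ such that $\Ad(g_\alpha)\circ\Phi_\alpha$ preserves $\eta_*\A$.
\end{prop}

\begin{proof}
First consider one variable, and the automorphism $\phi\colon(z,\partial)\mapsto(\partial,-z)$. Put $\epsilon(a)=\ang a/a$. Then $\nabla=\partial\,\epsilon(\theta)$, so $\phi(\nabla)=-z\,\epsilon(-\theta-1)$. Choose $g\in1+tR_\Q[\theta]\ps$ with $g(\theta)/g(\theta+1)=\epsilon(-\theta-1)$. Then
\[
g\,\phi(\nabla)\,g^{-1}=-z,\qquad g\,\phi(z)\,g^{-1}=\partial\,\epsilon(-\theta)=-z^{-1}\ang{-\theta}.
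\]
Both elements lie in $A^\square$. So $\phi(A^\square)$ is conjugate to $A^\square$ by an element of degree zero.

By Theorem \ref{glue} and Lemma \ref{acyc}, the restriction of $\A$ to $\eta^{-1}(V)$ is conjugate to the standard sheaf for the coordinates above. Operators extend across the origin of $\mathbb A^2$, so $\eta_*\A|_V$ is conjugate to the standard form on $V\times\mathbb A^2\times\mathbb G_m^{r-1}$. Now $\Phi_\alpha$ is $\phi\otimes\phi$ composed with a signed permutation of $z_1,z_2$. Hence the same is true of $\Phi_\alpha(\eta_*\A)|_V$. Since $H^1(X_\alpha,\eta_*\cP)\subset H^1(X,\cP)=0$, the second part of the proof of Theorem \ref{glue} applies to these two sheaves on $X_\alpha$.
\end{proof}

\subsection{Construction of $U_F$}\label{constr}
Since $H^1(X,\Dt)=0$, the ring $\Ut_F=\Gamma(X,\A_0)$ is a form of $\Ut$. Put $\mathcal G=1+t\Ut_\Q\ps$, and let $\mathcal N\subset\mathcal G$ be the stabiliser of $\Ut_F$, which is a closed subgroup. By Proposition \ref{four}, the stabiliser of $\Ut_F$ in $\mathcal G\rtimes W$ is an extension of $W$ by $\mathcal N$.

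If $g\in\mathcal N$ and $a\in\Lambda$, then $g^a\in\mathcal N$, because $\Ad(g^a)=\sum_j\binom aj(\Ad g-1)^j$ and $\binom aj\in\Lambda$. So the layers of the $t$-adic filtrations of $\mathcal N$ and $\mathcal G$ are $\Lambda$-modules, and $W$ has no higher cohomology with values in them. By successive approximation, our extensions of $W$ by $\mathcal N$ and by $\mathcal G$ split, and in each of them any two splittings are conjugate.

We may therefore replace $\A$ by a conjugate for which $\Ut_F$ is stable under $W$. We put
\[
U_F=\Ut_F^W .
\]
By averaging, this is a form of $U$. It lies in $\A_0(V)$ for every chart $V$, so it is an $F$-quantum group.

\subsection{Purity}\label{pur}
For uniqueness we must pass from one chart to the whole flag variety.

\begin{lem}
Let $V\subset\bigcap_wV_w$ be a dense chart. Suppose that $f\in\Dt(V)_\Q$ satisfies $[f,\Ut]\subset\Dt(V)+\Ut_\Q$. Then $f\in\Ut_\Q+\cP'(V)$.
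\end{lem}

\begin{proof}
Fix $w$, and consider the derivation
\[
[f,-]\colon\Dt(V_w)\to Q=\bigl(\Dt(V)/\Dt(V_w)\bigr)\otimes_\Lambda\Q/\Lambda .
\]
It kills $\Ut$, and we claim that it is zero. If not, some multiple $\delta\neq0$ of it is killed by a prime $p$. Then $\delta$ is a derivation of $\Dt(V_w)/p$ with values in $Q[p]$, and it kills $\Gamma(X,\Dt/p)=\Ut/p$.

The element $\Delta=\prod_{\alpha>0}(h_\alpha^p-h_\alpha)$ acts injectively on $Q[p]$, which is free over $\mathbb F_p[h_1,\dots,h_r]$. By \ref{class}(c), the locus $\Delta\ne0$ in $\tilde\g^{(1)}$ is the Frobenius twist of $G/T\times\mathfrak t^*_{\mathrm{reg}}$, which is affine. So every quasi-coherent $\Dt/p$-module is generated by its global sections once $\Delta$ is inverted.

Given $a\in\Dt(V_w)/p$, apply this to the left ideal $\mathcal K\subset\Dt/p$ of sections $s$ for which $sa$ is regular. For a global section $s$ of $\mathcal K$ we have $s\,\delta(a)=\delta(sa)-\delta(s)a=0$. On $V_w$ the ideal $\mathcal K$ is the unit ideal, so a power of $\Delta$ kills $\delta(a)$. Thus $\delta=0$, and the claim follows.

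By the claim and \eqref{eqsymb}, the class of $d\sigma(f)$ modulo integral forms is regular over $V_w$; here symbols and differentials are taken relative to $S$. This class is a closed form with coefficients in $\Q/\Lambda$, and it is exact over $V$. By Lemma \ref{symb}(2), tensored with $S$, it is exact over $V_w$. So there is $f_w\in\Dt(V_w)_\Q$ with $f-f_w\in\cP'(V)$. As $V$ is dense, $f_w-f_{w'}\in\cP'(V_w\cap V_{w'})$. The result now follows from $H^1(X,\cP')=0$.
\end{proof}

\subsection{Uniqueness and the centre}

\begin{proof}[Proof of Theorem \ref{thmA}]
Existence was shown in section \ref{constr}. Let $B$ be any $F$-quantum group. By Proposition \ref{coord}(1), there is a dense chart $V\subset\bigcap V_w$ such that $B$ lies in a conjugate $A'$ of $A=\A_0(V)$. Density gives $\Dt(V)\cap\Ut_\Q=\Ut$. Hence $\widetilde B=A'\cap\Ut_\Q\ps$ is a form of $\Ut$, topologically generated by $B$ and $S_F$. In particular it is stable under $W$, and $B=\widetilde B^W$. Likewise $\Ut_F=A\cap\Ut_\Q\ps$.

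We show that $A'$ is conjugate to $A$ under $\mathcal G$. Suppose that, after conjugating $A'$ and $\widetilde B$ by an element of $\mathcal G$, we have $A'\equiv A\pmod{t^n}$. For $m\le n$, the derivation $\delta_m(\Ut_F,\widetilde B)$ is the restriction of $\delta_m(A,A')$ whenever it is defined. Since $\Ut_\Q/\Ut$ injects into $\Dt(V)_\Q/\Dt(V)$, induction on $m$ gives $\widetilde B\equiv\Ut_F\pmod{t^n}$. By Corollary \ref{coord} we have $\delta_n(A,A')=[f,-]$, and the case $m=n$ shows that $f$ satisfies the hypothesis of Lemma \ref{pur}. So we may take $f\in\Ut_\Q$. Conjugating $A'$ by $1-t^nf$ then increases $n$.

In the limit we get $\widetilde B=g\Ut_Fg^{-1}$ with $g\in\mathcal G$. Both $W$ and $g^{-1}Wg$ are splittings of the stabiliser of $\Ut_F$. So after changing $g$ by an element of $\mathcal N$, we have $g\in\mathcal G^W=1+tU_\Q\ps$. Then $B=gU_Fg^{-1}$, which proves uniqueness.

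The centre of $U_F$ is $U_F\cap S_\Q^W\ps$. This contains $S_F^W$ and reduces into $S^W$ modulo $t$, so it equals $S_F^W$.

An isomorphism of deformations $U_F\cong U_{F'}$ extends to an automorphism of $U_\Q\ps$ which is trivial modulo $t$. By Whitehead's lemma it is inner, so $S_F^W=S_{F'}^W$. If $S_F\equiv S_{F'}\pmod{t^n}$, then $\delta_n(S_F,S_{F'})$ is a derivation which kills $S^W$. It vanishes, because $S$ is \'etale over $S^W$ away from $\prod_{\alpha>0}(h_\alpha+\rho(h_\alpha))$, and this element acts injectively on $S_\Q/S$. Thus $S_F=S_{F'}$. Setting $h_j=0$ for $j>1$, we get $\ang{h_1}_{F'}=\varphi(\ang{h_1}_F)$ with $\varphi\in x+tR[x]\ps$. This $\varphi$ is the required isomorphism.

Conversely, such a $\varphi$ satisfies $\ang a_{F'}=\varphi(\ang a_F)$ for all integers $a$, and hence identically. Since $\varphi(0)=0$, the laws $F$ and $F'$ then have the same standard forms.
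\end{proof}

By uniqueness, $U_F$ is compatible with base change between torsion-free rings.

\section{The multiplicative formal group}

\subsection{The dual Verma module}
Let $R=\Lambda$, $F=x+y+xy$ and $q=1+t$. Put $d_i=(\alpha_i,\alpha_i)/2\in\{1,2,3\}$ and $q_i=q^{d_i}$. Note that $2d_i$ is a unit in $\Lambda$. Let $U_q$ be the $t$-adically complete Drinfeld--Jimbo algebra over $\Q\ps$, with generators $E_i^\pm$, $H_i$, and with $K_i=q_i^{H_i}$. By \cite[\S4]{Dr} we may identify $U_q$ with $U_\Q\ps$, by an isomorphism which is the identity modulo $t$ and on the $H_i$.

Let $\mathbf f$ be Lusztig's divided power form of the positive part of $U_q$ over $\Lambda\ps$, with its twisted coproduct \cite[\S\S1.2, 1.4]{Lu}. Its graded dual $(\Of_q,*)$ is a flat deformation of $\Of(N)$, graded by the root lattice. Let $\psi_i\in\Of_q$ be dual to $E_i^+$.

The universal dual Verma module is $M_q=S_\Q\widehat\otimes\Of_q$. By the triangular decomposition, it is the completed span of the homogeneous maps $\psi\colon U_q\to S_\Q\ps$ such that $\psi(H_iv)=h_i\psi(v)$, and $\psi(v'v)=0$ whenever $v'$ has negative weight. The algebra acts by right translation. This description involves only the $H_i$, so it identifies $M_q$ with the classical module $(S\otimes\Of(N))_\Q\ps$.

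The element $H_i$ acts in degree $\nu$ by $h_i-\nu(h_i)$. Let $\sigma_i$ act in degree $\nu$ by $q^{(\alpha_i,\nu)}$. The definition of the coproduct and \cite[Proposition 3.1.6]{Lu} give
\begin{align}
E_i^+(\psi*\psi')&=E_i^+(\psi)*\sigma_i(\psi')+\psi*E_i^+(\psi'),\label{eqE}\\
(q_i-q_i^{-1})\,E_i^-(\psi)&=K_i(\psi)*\psi_i-q_i^{-h_i}\,\psi_i*\psi .\label{eqF}
\end{align}

\subsection{The Feigin homomorphism}
Choose a reduced word $(i_1,\dots,i_l)$ for the longest element $w_0$, and let $u_i$ be the simple root subgroups. The map $x\mapsto u_{i_1}(x_1)\cdots u_{i_l}(x_l)$ embeds $\mathbb G_m^l$ in the open cell of the Bott--Samelson variety. So it identifies $\mathbb G_m^l$ with a dense chart $V\subset N\subset X$. Put $A=A_0^\square(V)$.

Write $E^{(a)}=(E_{i_1}^+)^{(a_1)}\cdots(E_{i_l}^+)^{(a_l)}$. The coproduct of $E^{(a)}$ is $\sum_{b+c=a}q^{\beta(b,c)}E^{(b)}\otimes E^{(c)}$, for an integral bilinear form $\beta$. Hence $\psi\mapsto\sum_a\psi(E^{(a)})x^a$ is a homomorphism from $\Of_q$ to the quantum torus
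\[
\mathcal Q=\Lambda[x^{\pm1}]\ps,\qquad x^b*x^c=q^{\beta(b,c)}x^{b+c}.
\]
This is Feigin's homomorphism. Modulo $t$ it is restriction from $N$ to $V$.

\begin{lem}
The operators $E_i^\pm$ and $\ang{H_i}$ on $M_q$ are restrictions of elements of $A$.
\end{lem}

\begin{proof}
The element $H_i$ acts as $h_i-\sum_j\alpha_{i_j}(h_i)\theta_j$, which settles the case of $\ang{H_i}$. Left and right multiplication by $x^m$ are $x^mq^{\beta(m,\theta)}$ and $x^mq^{\beta(\theta,m)}$, and these lie in $A$. So the right side of \eqref{eqF} is given by an element of $A$, which vanishes modulo $t$. Since $(q_i-q_i^{-1})/t$ is a unit, this settles the case of $E_i^-$.

Modulo $t^n$, the ring $\mathcal Q$ is the Ore localisation of $\Of_q$ at a homogeneous lift of the equation of $N\smallsetminus V$. Indeed, both rings are flat over $\Lambda[t]/t^n$, and they agree modulo $t$. So the twisted derivation $E_i^+$ extends to $\mathcal Q$. Write
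\[
E_i^+(x^b)=\sum_mc_m(b)\,x^b*x^m,\qquad c_m(b)\in\Lambda\ps,
\]
where $x^m$ runs over the monomials of degree $-\alpha_i$. Then \eqref{eqE} says that
\[
c_m(b+b')=q^{\gamma_m(b')}c_m(b)+c_m(b'),\qquad\gamma_m(b)=(\alpha_i,\deg x^b)+\beta(m,b)-\beta(b,m).
\]
The left side is symmetric in $b$ and $b'$, so $c_m(b)\ang{\gamma_m(b')}=c_m(b')\ang{\gamma_m(b)}$. Take $b'=m$. Since $\gamma_m(m)=-2d_i$ is a unit, we obtain the convergent sum
\[
E_i^+=\sum_m\frac{c_m(m)}{\ang{-2d_i}}\,x^mq^{\beta(\theta,m)}\ang{\gamma_m(\theta)}\in A.\qedhere
\]
\end{proof}

\subsection{Comparison with the classical action}

\begin{proof}[Proof of Theorem \ref{thmB}]
An element of $\Dt(V)_\Q\ps$ which kills the image of $M_q$ is zero. So the Lemma gives a homomorphism $\iota_q\colon U_\Q\ps\to\Dt(V)_\Q\ps$, congruent modulo $t$ to the classical embedding $\iota$.

Composing our identification of $M_q$ with Feigin's map gives an $S$-linear map of degree zero
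\[
g=\sum_nt^ng_n\colon(S\otimes\Of(N))_\Q\ps\to(S\otimes\Of(V))_\Q\ps ,
\]
with $g_0$ the restriction map and $\iota_q(v)g=g\,\iota(v)$. We show by induction that each $g_n$ is a differential operator. By the intertwining relation and the inductive hypothesis, $[\iota(v),g_n]$ is one for every $v\in\operatorname{Lie}N$. Write $g_n$ uniquely as a possibly infinite sum $\sum_bf_b\,b$. Here $f_b\in(S\otimes\Of(V))_\Q$, and $b$ runs over a homogeneous basis of the right invariant differential operators on $N$. Then $[\iota(v),g_n]=\sum_bv(f_b)\,b$, so all but finitely many $f_b$ lie in $S_\Q$. As $g_n$ has degree zero, such an $f_b$ vanishes unless $b$ has degree zero. So the sum is finite.

Thus $\iota_q=\Ad(g)\circ\iota$ with $g\in1+t\Dt(V)_\Q\ps$. Put $B=\iota_q^{-1}(A)$. Its reduction modulo $t$ lies in $U_\Q\cap\Dt(V)=U$. By the Lemma, $B$ contains the $E_i^\pm$ and $\ang{H_i}$, whose reductions generate $U$ over $\Lambda$. So $B$ is a form of $U$, topologically generated by these elements. It is an $F$-quantum group, and Theorem \ref{thmA} applies.
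\end{proof}

\section{The Beilinson--Bernstein theorem for $U_F$}

\subsection{Twisted difference operators}\label{spec}
Let $R$ be the Lazard ring over $\Lambda$, and let $R\ps\to\oo$ classify the pair $(F,\tau)$ of section \ref{results}. A subscript $\oo$ denotes $\pi$-adically completed base change, and a subscript $L$ means that $\pi$ is then inverted. We obtain $U_\oo$, $\Ut_\oo$, $S_\oo$ and the sheaves $\A_{\mu,\oo}$. They are flat over $\oo$, and reduce modulo $\pi$ to the classical objects over $k$.

The ring $S_\oo$ is a restricted power series ring in the $\ang{h_j}$. A weight $\lambda$ is the same as a homomorphism $S_\oo\to\oo$, given by $\ang h\mapsto\lambda(h)$. Put $Z=S_\oo^W$ and
\[
U^\lambda=U_\oo\otimes_Z\oo_\lambda,\qquad\D^\lambda(\mu)=\A_{\mu,\oo}\otimes_{S_\oo}\oo_\lambda,\qquad\D^\lambda=\D^\lambda(0).
\]
Locally $\A_\mu$ contains a unit of $\A$, so $\D^\lambda(\mu)$ is an invertible $(\D^{\lambda+\mu},\D^\lambda)$-bimodule. We write $\M(\mu)$ for the corresponding twist of a $\D^\lambda$-module $\M$. The $\D^\lambda$-module
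\[
\mathcal E_\mu=\D^{\lambda+\mu}(-\mu)
\]
represents the functor $\M\mapsto\Gamma(\M(\mu))$.

The formalism of \cite[\S\S3.2--3.4]{Be} applies to $\D^\lambda$. Thus it is a coherent sheaf of rings, and its rings of sections on charts are Noetherian. They have finite global dimension, because their reductions do. Every coherent $\D^\lambda_L$-module is $\M_L$ for some coherent $\M$ which is flat over $\oo$.

\begin{lem}
\begin{enumerate}
\item For $\mu\in P^+$, the sheaf $\D^\lambda(\mu)$ is acyclic and has non-zero global sections. The ring $\Gamma(\D^\lambda)$ equals $U^\lambda$, and is a Noetherian domain.
\item Let $\M$ be coherent and flat over $\oo$. Then each $H^i(X,\M)$ is finitely generated over $U^\lambda$, and $\M$ is a quotient of some $\mathcal E_\mu^{\oplus a}$ with $\mu\in P^+$.
\end{enumerate}
\end{lem}

\begin{proof}
The groups $H^i(X,\M)$ are derived $\pi$-complete, and $H^i(X,\M)/\pi$ embeds in $H^i(X,\M/\pi)$. So Nakayama's lemma lets us check vanishing and finite generation modulo $\pi$. When $H^1$ vanishes, sections of $\M/\pi$ lift. Part (1) now follows from \ref{class}(a) and (b).

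By \ref{class}(c), $\M/\pi$ is a coherent sheaf on a scheme which is projective over $\g^{*(1)}$. Twisting by $pn\rho$ amounts to tensoring with the $n$-th power of an ample line bundle on that scheme. So (2) follows from Serre's theorems.
\end{proof}

This proves the first assertion of Theorem \ref{thmC}.

\subsection{Boundedness and duality}\label{dual}
Let $\Loc=\D^\lambda_L\otimes^{\mathbf L}_{U^\lambda_L}-$ be the left adjoint of $R\Gamma$. By Lemma \ref{spec}(1), $R\Gamma\circ\Loc$ is the identity on complexes which are bounded above.

\begin{lem}
If $\lambda$ is regular, then $\Loc$ has finite cohomological amplitude.
\end{lem}

\begin{proof}
Let $1\ne w\in W$. Since $\mathbb G$ is a $\Lambda$-module, $(P\otimes\mathbb G)^w=P^w\otimes\mathbb G$. Some coroot vanishes on $P^w$, so $w$ does not fix $\lambda+\rho$. Hence $S_\oo$ is \'etale over $Z$ at the $L$-point $\lambda$. It follows that, on a chart $V$, the ring $\D^\lambda_L(V)$ is a direct factor of $A\otimes_ZL_\lambda$, where $A=\A_{0,\oo}(V)$.

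The ring $A$ is flat over $S_\oo$, and hence over $Z$. The ring $\Ut_\oo$ is flat over $Z$ because it has a finite \v Cech resolution by such rings, and so is its direct summand $U_\oo$. Therefore
\[
(A\otimes_ZL_\lambda)\otimes^{\mathbf L}_{U^\lambda_L}M=A\otimes^{\mathbf L}_{U_\oo}M
\]
for every $U^\lambda_L$-module $M$. Finally $U_\oo$ has finite global dimension, since $U(\g_k)$ does.
\end{proof}

\begin{prop}
For every weight $\lambda$ and every $\M\in D^b_{\mathrm{coh}}(\D^\lambda_L)$, the natural map
\[
\RHom_{\D^\lambda_L}(\M,\D^\lambda_L)\to\RHom_{U^\lambda_L}(R\Gamma\M,U^\lambda_L)
\]
is an isomorphism.
\end{prop}

\begin{proof}
It suffices to prove the same statement over $\oo$, for a coherent module which is flat over $\oo$. Both sides are then derived $\pi$-complete, so we may reduce modulo $\pi$. Write $\bar\D$ and $\bar U$ for the reductions.

By \ref{class}(c), $\bar\D$ is an Azumaya algebra on a smooth variety with trivial canonical bundle. This variety has dimension $\dim\g-r$, and is proper over $\g^{*(1)}=\operatorname{Spec}Z_0$. The reduced trace identifies $\bar\D$ with its dual. So Grothendieck duality gives a trace $\bar U\to Z_0[r]$ for which the composite
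\[
\RHom_{\bar\D}(\M,\bar\D)\to\RHom_{\bar U}(R\Gamma\M,\bar U)\to\RHom_{Z_0}(R\Gamma\M,Z_0[r])
\]
is an isomorphism. Taking $\M=\bar\D$, we see that $\RHom_{\bar U}(M,\bar U)\to\RHom_{Z_0}(M,Z_0[r])$ is an isomorphism for $M=\bar U$. By free resolutions, it is one for every $M$ which is bounded above. Hence the first arrow is an isomorphism as well.
\end{proof}

\subsection{The derived equivalence}

\begin{proof}[Proof of Theorem \ref{thmC}(1)]
We must show that the counit $\Loc R\Gamma\M\to\M$ is an isomorphism. By Lemma \ref{spec}(2), and since both functors have finite amplitude, it is enough to treat $\M=\mathcal E_{\mu,L}$ with $\mu\in P^+$.

Let $\mathcal K$ be the cone of the counit. It is bounded by Lemma \ref{dual}, and $R\Gamma\mathcal K=0$. So $\RHom(\mathcal K,\D^\lambda_L)=0$ by Proposition \ref{dual}. The complex $\mathcal K$ is locally perfect, so $\RHom(\mathcal K,-)$ has finite amplitude. Since $\Loc R\Gamma\M$ is represented by a complex of finite free modules which is bounded above, we get $\RHom(\mathcal K,\Loc R\Gamma\M)=0$. Therefore
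\[
\M\cong\Loc R\Gamma\M\oplus\mathcal K .
\]
The endomorphism ring of $\M$ is the opposite of the domain $U_L^{\lambda+\mu}$, so one of the summands is zero. We cannot have $\M\cong\mathcal K$, because $\Hom(\M,\D^\lambda_L)=\Gamma(\D^\lambda(\mu))_L\neq0$. So $\mathcal K=0$.
\end{proof}

\subsection{Exactness of global sections}\label{bott}

\begin{lem}
Let $\alpha$ be a simple root, $s=s_\alpha$, and $\kappa$ a weight. Let $\nu\in P$ satisfy $\nu(\alpha^\vee)=-m\le0$. If $\kappa(\alpha^\vee)\neq j\cdot1$ for $0\le j\le m-2$, then
\[
R\Gamma(\D^\kappa(\nu))_L\cong R\Gamma(\D^{s\cdot\kappa}(s\nu))_L .
\]
\end{lem}

\begin{proof}
Over a cell of $X_\alpha$ we may replace $\A$ by the standard form for the coordinates of section \ref{four}. We compute $R\eta_*\A$ using the cover $\{z_1\ne0\}$, $\{z_2\neq0\}$. The \v Cech complex is a completed direct sum of components of bidegree $(n_1,n_2)$ in $z_1,z_2$. Those which contribute to $\A_\mu$ have $n_1+n_2=\mu(\alpha^\vee)$.

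Where $z_1z_2\ne0$, the component of bidegree $(n_1,n_2)$ is $z_1^{n_1}z_2^{n_2}B$. Here $B$ is the component of bidegree $(0,0)$, in which $\ang{\theta_1}$ and $\ang{\theta_2}$ are central. If $n_i\ge0$, then all its elements are regular along $z_i=0$. If $n_i<0$, the regular ones are the multiples of
\[
b_i=\prod_{0\le j<-n_i}\ang{\theta_i-j},
\]
because $\nabla_i^{-n_i}=z_i^{n_i}b_i$. This description holds over both $R\ps$ and $\oo$, and in both cases $\eta_*$ has the standard monomial basis. So $\eta_*$ commutes with our base change, and $R^1\eta_*$ is the sum of the modules $B/(b_1,b_2)$ over $n_1,n_2<0$.

In particular $R^1\eta_*\A_{s\nu,\oo}=0$. Now $\ang{h_\alpha-j_1-j_2}$ lies in the ideal generated by $\ang{\theta_1-j_1}$ and $\ang{\theta_2-j_2}$. Hence $R^1\eta_*\A_{\nu,\oo}$ is killed on the right by a product of elements $\ang{h_\alpha-j}$ with $0\le j\le m-2$. By hypothesis these do not vanish at $\kappa$. Since the sheaves $\A_{\mu,\oo}$ are flat over $S_\oo$, we obtain
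\[
R\Gamma(\D^\kappa(\nu))_L=R\Gamma(X_\alpha,\eta_*\A_{\nu,\oo})\otimes^{\mathbf L}_{S_\oo}L_\kappa ,
\]
and similarly for $(s\cdot\kappa,s\nu)$. Proposition \ref{four} gives an isomorphism $\eta_*\A_{\nu,\oo}\cong\eta_*\A_{s\nu,\oo}$ which is semilinear for the action of $s$ on $S_\oo$. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}(2) and (3)]
Let $\lambda$ be dominant and let $\mu\in P^+$. We apply the Lemma along a reduced word for $w_0$, starting from $(\kappa,\nu)=(\lambda+\mu,-\mu)$. At the step from $w$ to $s_\alpha w$, we have $\kappa=w\cdot(\lambda+\mu)$ and $\nu=-w\mu$, and the root $\beta=w^{-1}\alpha$ is positive. So $m=\mu(\beta^\vee)\ge0$, and
\[
\kappa(\alpha^\vee)-j\cdot1=(\lambda+\rho)(\beta^\vee)+(m-1-j)\cdot1 .
\]
By dominance this is non-zero for $j\le m-2$. We conclude that
\[
R\Gamma(\mathcal E_\mu)_L\cong R\Gamma\bigl(\D^{w_0\cdot(\lambda+\mu)}(-w_0\mu)\bigr)_L .
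\]
Since $-w_0\mu\in P^+$, Lemma \ref{spec}(1) shows that $\mathcal E_{\mu,L}$ is acyclic.

By Lemma \ref{spec}(2), every coherent $\D^\lambda_L$-module has a left resolution by finite sums of these modules. As $\Gamma$ has finite cohomological dimension, every coherent module is acyclic. This proves (2). If $\lambda$ is also regular, the equivalence in (1) is therefore exact for the standard $t$-structures. It restricts to an equivalence of their hearts, which is (3).
\end{proof}

\end{document}
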